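\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{{\bf P}}
\newcommand{\m}{{\sf m}}
\newcommand{\n}{{\sf n}}
\newcommand{\cO}{{\cal O}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\eq}{\operatorname{eq}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\head}[1]{\par\vspace{5mm}\noindent{\bf #1}}

\begin{document}

\title{Quadratic bounds on cohomology and regularity of\\ locally Cohen-Macaulay varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of any characteristic, and let
$X\subseteq\PP^N_K$ be a nondegenerate variety (irreducible and reduced) of
dimension $n\geq1$, codimension $e\geq 2$ and degree $d$. We write $\reg(X)$
for the Castelnuovo-Mumford regularity of its ideal sheaf ${\cal I}_X$, and
$\eq(X)$ for the least $t$ such that ${\cal I}_X(t)$ is generated by global
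sections. Thus $\eq(X)$ is the degree of the equations needed to define $X$ as
a scheme, and $\eq(X)\leq\reg(X)$.

Eisenbud and Goto \cite{EG} conjectured that $\reg(X)\leq d-e+1$. This holds
for curves \cite{GLP}, but McCullough and Peeva \cite{MP} showed that no
polynomial in $d$ bounds the regularity of all varieties. Counterexamples of
fixed dimension are given in \cite{Ch}, \cite{Han}. A bound in terms of $d$
alone does exist \cite{CCMPV}; the explicit one in \cite{CLM} has Ackermann
type growth.

We are concerned with locally Cohen-Macaulay varieties. Such a variety is
$k$-Buchsbaum for some $k$, which means that the $k$-th power of the irrelevant
ideal kills its intermediate cohomology. A series of papers (\cite{SV},
\cite{HMV}, \cite{HV}, \cite{HM}, \cite{NS}) bounds the regularity in terms of
$k$. Miyazaki and Vogel \cite{MV} proved that
$$\reg(X)\leq\left\lceil\frac{d-1}{e}\right\rceil+nk-r+1$$
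for a $(k,r)$-Buchsbaum variety with $k\geq1$, where $r=1$ is the
$k$-Buchsbaum case. These results leave open how large $k$ can be, and hence
how large the regularity of a locally Cohen-Macaulay variety of given degree
can be. For complex surfaces Kwak \cite{Kw}, building on a thesis of Greenberg,
obtained $\reg(X)\leq(d-e+1)d-(2e+1)$ with no hypothesis on the singularities.

In this paper we eliminate $k$ and find the true order of growth. It is
$d^2/e$, the order of Castelnuovo's bound for the {\em genus} of a curve. For
every locally Cohen-Macaulay variety we show in (3.1) and (3.2) that
$$\reg(X)\leq\left\lceil\frac{d-1}{e}\right\rceil+\frac{n(d-2)^2}{e-1},
\qquad
\eq(X)\leq\frac{(d-2)^2}{2(e-1)}+d-e+1 .$$
Conversely, we show in (4.3) that for every $\varepsilon>0$ there is a constant
$C$ such that, whenever $n\geq2$, $e\geq n+1$ and $d\geq Ce$, some locally
Cohen-Macaulay variety with these invariants satisfies
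$$\reg(X)\geq\eq(X)\geq(1-\varepsilon)\,\frac{d^2}{4(e+2n+C)} .$$
In this range the bound on $\eq(X)$ is therefore optimal up to an absolute
constant, and asymptotically up to a factor $2$ as $e/n$ and $d/e$ grow. The
bound on $\reg(X)$ is optimal up to a factor $O(n)$. In each dimension
$n\geq 2$, the largest regularity of a locally Cohen-Macaulay variety of degree
$d$ has order exactly $d^2$.

For the upper bounds we project $X$ onto $\PP^n$ and take determinants, as
Greenberg and Kwak do for surfaces. The new step is to choose a separate
projection for each point $x\in X$ and to prove a Castelnuovo inequality for
the fibre through $x$, however singular $x$ may be. This gives annihilators of
the local cohomology of small degree, to which the spectral sequence of
\cite{MV} applies. The examples use the quadratic growth of the height of a
section of an elliptic surface. H\`a and Trung \cite{HT} use the same property
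of cubic pencils to obtain symbolic powers of large regularity.

Section 2 constructs the annihilators and locates the degrees in which the
local cohomology can be nonzero. Its main statement is (2.2). Section 3 derives
the two bounds above. Section 4 contains the examples, including examples for
the individual local cohomology modules, and lists what remains open.

\section{Bounds on local cohomology}

We keep the notation $X$, $n$, $e$, $d$ of the introduction. Let $I$ be the
ideal of $X$ in the polynomial ring $T=K[X_0,\dots,X_N]$, let $R=T/I$, and let
$\m$ be the irrelevant ideal of $R$. We put
$a_i(R)=\sup\{t;\,H^i_\m(R)_t\neq0\}$, so that
$\reg(X)=1+\max_i\{a_i(R)+i\}$. Two integers will occur throughout:
$$\rho=\left\lceil\frac{d-1}{e}\right\rceil,\qquad
P=\sum_{t\geq1}\max\{0,\,d-2-t(e-1)\}.$$
The number $P$ is Castelnuovo's bound for the genus of a curve of degree $d-1$
in $\PP^e$. Comparing the sum with an integral gives
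$$P\leq\frac{(d-2)^2}{2(e-1)}.$$
For a finite subscheme $Z$ of a projective space, $h_Z$ denotes its Hilbert
function. We need Castelnuovo's lemma, which is due to Ballico \cite{Ba} in
positive characteristic, and a standard consequence of it (\cite{MV}, (3.1)).

\head{Lemma 2.1.} {\em
1) A nondegenerate projective variety of degree $d'$ and codimension $c\geq1$
meets a general linear space of dimension $c$ in a reduced scheme $\Gamma$ of
$d'$ points, and $h_\Gamma(t)\geq\min\{d',tc+1\}$ for all $t\geq0$.

2) $a_{n+1}(R)+n+1\leq\rho$.}

\vspace{5mm}

All our upper bounds come from the next theorem. It assumes the
Cohen-Macaulay property at a single point only.

\head{Theorem 2.2.} {\em
Let $x\in X$ be a closed point such that $\cO_{X,x}$ is Cohen-Macaulay. Then
there exist a Noether normalization $A\subseteq R$ generated by linear forms, a
graded free $A$-submodule $F\subseteq R$, and a form $f\in A$ such that
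\begin{enumerate}
\item[1)] $F$ has a homogeneous basis $u_1=1,u_2,\dots,u_d$ with
$\deg u_i\leq d-e$;
\item[2)] $fR\subseteq F$, $f(x)\neq0$ and $\deg f\leq P$.
\end{enumerate}}

The proof needs three preparations. The first concerns curve singularities.

\head{Lemma 2.3.} {\em
Let $(O,\m_O)$ be the local ring of an integral curve at a closed point, and
let $\tilde O$ be its normalization. Let $\xi\in\m_O$ satisfy
$\m_O\tilde O=\xi\tilde O$, and let $\n$ be the maximal ideal of $O/\xi O$. Then
$$\sum_{j\geq1}\dim_K\n^j\leq\dim_K\tilde O/O .$$}

\head{Proof.}
The modules $O_j=\tilde O\cap\xi^{-j}O$ form a chain
$O=O_0\subseteq O_1\subseteq\cdots\subseteq\tilde O$. We have
$\m_O^j\subseteq O\cap\xi^j\tilde O=\xi^jO_j$. For $j\geq 1$ the kernel of
$\xi^jO_j\to O/\xi O$ is $\xi O\cap\xi^j\tilde O=\xi^jO_{j-1}$. Hence
$\dim_K\n^j\leq\dim_KO_j/O_{j-1}$, and we sum over $j$.

\vspace{5mm}

Now let $x$ be as in (2.2), and suppose that $X$ is not a cone with vertex $x$.
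Let $V$ be the space of linear forms vanishing at $x$. It defines the
projection $p:X\setminus\{x\}\to\PP^{N-1}$. The closure $Y$ of the image is a
nondegenerate variety of dimension $n$ and codimension $e-1$. Let $d'$ be its
degree, so that $d'\geq e$. Let $\eta$ be the degree of the generically finite
map $p$, which may be inseparable.

We choose general forms $x_2,\dots,x_n\in V$, and then a general form
$x_1\in V$. Consider the schemes
$$C=X\cap V(x_2,\dots,x_n),\qquad Z=C\cap V(x_1),\qquad
\Gamma=Y\cap V(x_1,\dots,x_n).$$

\head{Lemma 2.4.} {\em
The variety $X$ is Cohen-Macaulay at every point of $C$, and $C$ is an integral
curve of degree $d$.}

\head{Proof.}
The system $V$ has no base point on $X\setminus\{x\}$. So $n-1$ general members
cut a given closed subset of $X\setminus\{x\}$ of dimension $q$ in dimension at
most $q-n+1$. The non-Cohen-Macaulay locus of $X$ has dimension at most $n-2$
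and does not contain $x$, so $C$ misses it. For the same reason $C$ has
dimension one and meets the singular locus of $X$ in a finite set. It follows
that $C$ is a Cohen-Macaulay curve of degree $d$. It is irreducible by
Bertini's theorem (\cite{Jo}, Th\'eor\`eme 6.3), because $\dim Y=n$.

It remains to see that $C$ is generically reduced. Let $G$ be the Grassmannian
of $(e+1)$-planes through $x$. The pairs $(y,\Lambda)$, where $\Lambda\in G$
and $y\neq x$ is a smooth point of $X$ lying on $\Lambda$, form an irreducible
variety of dimension $\dim G+1$. For fixed $y$, a general $\Lambda$ containing
the line $\overline{xy}$ meets the embedded tangent space at $y$ in a line. So
the pairs at which $\Lambda$ is not transversal to $X$ form a proper closed
subset, of dimension at most $\dim G$. A general $\Lambda$ therefore has only
finitely many such points $y$, as required.

\vspace{5mm}

In particular $Z$ is finite of length $d$. Its points need not be in general
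position, and its component at $x$ can be very large. The following inequality
takes the place of Castelnuovo's lemma.

\head{Proposition 2.5.} {\em
Let $g$ be the arithmetic genus of $C$. Then $h_Z(1)=e+1$, and
$$\sum_{t\geq1}\bigl(d-h_Z(t)\bigr)\leq P+g .$$}

\head{Proof.}
Put $Z'=Z\setminus\{x\}=p^{-1}(\Gamma)$. We write $\cO_{Z'}$ and $\cO_\Gamma$
for the rings of functions on these finite schemes, and $\n$ for the maximal
ideal of $\cO_{Z,x}$. Choose a linear form $x_0$ with no zero on $Z$, and a
form $y\in V$ with no zero on $\Gamma$. We evaluate forms of degree $t$ on $Z'$
by dividing by $y^t$, and at $x$ by dividing by $x_0^t$.

The set $\Gamma$ lies in the open part of $Y$ over which $p$ is finite and
flat. Each fibre of $Z'\to\Gamma$ is thus a subscheme of length $\eta$ of a
line through $x$, and $z=x_0/y$ is an affine coordinate on that line with $x$
removed. Hence
$$\cO_{Z'}=\cO_\Gamma\oplus\cO_\Gamma z\oplus\cdots\oplus\cO_\Gamma z^{\eta-1}.$$
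For $t\geq1$ consider the space of forms
$$U_t=\sum_{0\leq j<\min\{t,\eta\}}x_0^{\,j}\,\Sym^{t-j}V .$$
Its image in $\cO_{Z'}$ has dimension $\sum_jh_\Gamma(t-j)$. All forms in $U_t$
vanish at $x$, while $x_0^t$ does not. Therefore
\begin{equation}\label{hz}
h_Z(t)\geq1+\sum_{0\leq j<\min\{t,\eta\}}h_\Gamma(t-j).
\end{equation}
By (2.1) we have $h_\Gamma(i)\geq e$ for all $i\geq1$. Since $Z$ lies in an
$e$-plane, this gives $h_Z(1)=e+1$. Let $\tau\geq1$ be the least integer with
$h_\Gamma(\tau)=d'$. We split the sum into two ranges.

First let $1\leq t<\tau+\eta-1$. The smallest argument occurring in (\ref{hz})
is $t'=\max\{1,t-\eta+1\}$. Either $t'=1$ or $t'<\tau$, and in both cases (2.1)
gives $h_\Gamma(t')\geq t'(e-1)+1$. Each of the other $t-t'$ terms is at least
$e$. So $h_Z(t)\geq t(e-1)+2$, and these values of $t$ contribute at most $P$.

Now let $t\geq\tau+\eta-1$. Then $U_t$ maps onto $\cO_{Z'}$, and it maps into
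$\n^{t-\eta+1}$ at $x$. The space of all forms of degree $t$ maps onto
$\cO_{Z,x}/\n^{t-\eta+1}$. Correcting by elements of $U_t$, we see that it maps
onto $\cO_{Z'}\times\cO_{Z,x}/\n^{t-\eta+1}$. Hence
$$d-h_Z(t)\leq\dim_K\n^{t-\eta+1},\qquad t-\eta+1\geq1 .$$
Since $x_1$ is general in $V$, it has the least possible order on every branch
of $C$ at $x$. So (2.3) applies to $O=\cO_{C,x}$ and $\xi=x_1/x_0$. It shows
that these values of $t$ contribute at most $\dim_K\tilde O/O$. This number is
at most $g$, because $C$ is integral.

\head{Proof of (2.2).}
Suppose first that $X$ is a cone with vertex $x$. Then $R$ is a polynomial ring
in one variable over a graded ring whose local ring at the irrelevant ideal is
$\cO_{X,x}$. So $R$ is Cohen-Macaulay, and we take any $A$, with $F=R$ and
$f=1$. The degree bound in 1) holds because the $h$-vector $(1,e,\dots)$ of $R$
has sum $d$.

Otherwise we use the notation above and put $A=K[x_0,\dots,x_n]$. Since $x_0$
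has no zero on $Z$, these forms define a finite map $\pi:X\to\PP^n$ of degree
$d$. The scheme $Z$ is the fibre over $q=\pi(x)$, and $C$ is the preimage of a
line $\ell$ through $q$. The sheaf ${\cal B}=\pi_*\cO_X$ is torsion free of
rank $d$. The open set $\Omega$ on which it is locally free has complement of
codimension at least two, and it contains $\ell$ by (2.4). From
$\chi({\cal B}|_\ell)=\chi(\cO_C)=1-g$ we get
$$\det({\cal B}|_\Omega)\cong\cO_\Omega(1-g-d).$$

The images of the spaces $x_0^{-t}R_t$ form an increasing filtration of
$H^0(\cO_Z)$. Choose forms $u_1=1,u_2,\dots,u_d\in R$, of degrees
$b_1,\dots,b_d$, which give a basis adapted to this filtration. Then
$\#\{i;\,b_i\leq t\}=h_Z(t)$. The function $h_Z$ increases strictly until it
reaches $d$, and $h_Z(1)=e+1$. So $b_i\leq d-e$. Moreover (2.5) gives
$$\sum_{i=1}^db_i=\sum_{t\geq0}\bigl(d-h_Z(t)\bigr)\leq d-1+P+g .$$

The map $\varphi:\bigoplus_i\cO_{\PP^n}(-b_i)\to{\cal B}$ defined by the $u_i$
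is an isomorphism near $q$. Hence $F=\sum_iAu_i$ is free. The determinant of
$\varphi$ on $\Omega$ extends to a form $f\in A$ with $f(q)\neq0$ and
$$\deg f=\sum_ib_i+1-g-d\leq P .$$
The adjugate of $\varphi$ is a map
$\psi:{\cal B}|_\Omega\to\bigoplus_i\cO_\Omega(\deg f-b_i)$ with
$\varphi\psi=f$. For a form $u\in R$, the components of $\psi(u)$ extend from
$\Omega$ to $\PP^n$, so they lie in $A$. Thus $fu\in F$, which finishes the
proof of (2.2).

\vspace{5mm}

We can now bound the local cohomology on both sides. The spectral sequence step
for the upper bound is a case of \cite{MV}, (2.5). We include it, since the
lower bound comes from the same spectral sequence.

\head{Theorem 2.6.} {\em
Assume that $X$ is locally Cohen-Macaulay. If $P=0$, then $R$ is
Cohen-Macaulay. If $P\geq1$, then:
\begin{enumerate}
\item[1)] There is a system of parameters $f_0,\dots,f_n\in R_P$ which
annihilates $H^i_\m(R)$ for all $i\leq n$.
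\item[2)] If $1\leq i\leq n$ and $H^i_\m(R)_t\neq0$, then
$$-2(i-1)P\leq t\leq a_{n+1}(R)+2(n+1-i)P .$$
\end{enumerate}}

\head{Proof.}
Let $x\in X$, and take $A$, $F$, $f$ as in (2.2). Multiplication by $f$ on $R$
factors, as an $A$-linear map, through the free module $F$. Local cohomology
may be computed over $A$, so $f$ kills $H^i_\m(R)$ for $i\leq n$. If $P=0$,
then $f$ is a nonzero constant and $R$ is Cohen-Macaulay.

Let $P\geq1$. Multiplying $f$ by a power of a linear form not vanishing at $x$,
we may assume that $\deg f=P$. Thus the forms of degree $P$ which kill these
modules have no common zero on $X$. Taking $n+1$ general ones proves 1).

For 2), tensor the Koszul cochain complex on $f_0,\dots,f_n$ with the \v Cech
complex of $R$ for $\m$. The Koszul cohomology has finite length, so we get a
spectral sequence of graded modules
$$E_1^{p,q}=H^q_\m(R)(pP)^{\oplus\binom{n+1}{p}}\ \Longrightarrow\
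H^{p+q}(f_0,\dots,f_n;R).$$
By 1), the differential $d_1$ is zero in the rows $q\leq n$. Suppose that
$H^i_\m(R)_t\neq0$ with $1\leq i\leq n$.

No nonzero differential leaves $E^{n+1,i}$, and the abutment vanishes in
cohomological degree $n+1+i$. So the corresponding graded piece of $E^{n+1,i}$
is hit from $E^{n-j,i+j}$ for some $j\geq1$. This gives
$$t\leq a_{i+j}(R)+(j+1)P\leq a_{i+j}(R)+2jP .$$
The upper bound follows by descending induction on $i$.

The lower bound holds for $i=1$, because $H^0(\cO_X(t))=0$ for $t<0$. Let
$i\geq2$, and consider $E^{0,i}$ in degree $t$. If a nonzero part of it
survives, then $R_{t+iP}\neq0$, so $t\geq-iP\geq-2(i-1)P$. Otherwise it maps
nontrivially to $E^{j+1,i-j}$ for some $j\geq 1$, and $i-j\geq1$ because
$H^0_\m(R)=0$. By induction on $i$ we have $t+(j+1)P\geq-2(i-j-1)P$. Since
$j+1\leq2j$, we again get $t\geq-2(i-1)P$.

\head{Corollary 2.7.} {\em
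If $X$ is locally Cohen-Macaulay and $P\geq1$, then $X$ is $k$-Buchsbaum for
$k=\rho+n(2P-1)$.}

\head{Proof.}
By (2.6) and (2.1), each $H^i_\m(R)$ with $i\leq n$ is concentrated in at most
$k$ consecutive degrees.

\section{Bounds on regularity and on defining equations}

The first theorem of this section has the shape of the bounds in \cite{NS} and
\cite{MV}, but $k$ no longer appears in it.

\head{Theorem 3.1.} {\em
Let $X\subseteq\PP^N_K$ be a nondegenerate locally Cohen-Macaulay variety of
dimension $n$, codimension $e\geq2$ and degree $d$. Then
$$\reg(X)\leq\rho+1+n\max\{2P-1,0\}\leq
\left\lceil\frac{d-1}{e}\right\rceil+\frac{n(d-2)^2}{e-1}.$$}

\head{Proof.}
If $P=0$, then $\reg(X)\leq\rho+1$ by (2.6) and (2.1). The second inequality
then holds because $d\geq e+1$. If $P\geq1$, the same two results give
$$a_i(R)+i\leq\rho+(n+1-i)(2P-1)\qquad(1\leq i\leq n+1).$$
This proves the first inequality. The second follows from
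$1+n(2P-1)\leq2nP$.

\head{Remark.}
For $d\leq2e$ we have $P=d-e-1$, so the bound is linear in $d$. For
$e\geq n+1$ we get $\reg(X)\leq\rho+(d-2)^2$, whatever the dimension.

\vspace{5mm}

The bound for the defining equations never involves the dimension.

\head{Theorem 3.2.} {\em
Let $X\subseteq\PP^N_K$ be any nondegenerate variety of codimension $e\geq2$
and degree $d$. Then the forms of degree $P+d-e+1$ in $I$ generate
${\cal I}_X$ at every Cohen-Macaulay point of $X$. If $X$ is locally
Cohen-Macaulay, then
$$\eq(X)\leq P+d-e+1\leq\frac{(d-2)^2}{2(e-1)}+d-e+1 .$$}

\head{Proof.}
Let $x$ be a Cohen-Macaulay point, and take $A$, $u_i$, $f$ as in (2.2). We
regard $A$ as a subring of $T$, and lift the $u_i$ to forms
$\tilde u_i\in T$ with $\tilde u_1=1$. Since $fR\subseteq F$, the ideal $I$
contains forms
$$fX_\alpha\tilde u_i-\sum_jc_{\alpha ij}\tilde u_j,\qquad c_{\alpha ij}\in A,$$
for all $\alpha$ and $i$. They have degree at most $P+d-e+1$. Let $J$ be the
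ideal they generate. The $A_f$-span of the $\tilde u_i$ in $(T/J)_f$ contains
$1$ and is stable under all $X_\alpha$, so it is the whole ring. This ring maps
onto $R_f$, which is free over $A_f$ on the $u_i$. Hence $J_f=I_f$, which
proves the first assertion.

For the second assertion we must also treat points outside $X$. If $P=0$, then
$d=e+1$ and $\reg(X)\leq2$ by (3.1), which suffices. In general, let
$y\notin X$. Choose $n$ general linear forms $x_1,\dots,x_n$ vanishing at $y$.
They cut $X$ in a finite scheme $Z$, of length $d$. This scheme spans the
$e$-plane $\Lambda=V(x_1,\dots,x_n)$. Indeed, general hyperplanes through $y$
cut $X$ successively in irreducible Cohen-Macaulay schemes, down to a curve.
These are generically reduced by the transversality argument of (2.4), hence
integral, and a hyperplane section of a nondegenerate integral scheme of
positive dimension spans its hyperplane. So $h_Z(1)=e+1$, and $h_Z(t)=d$ for
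$t\geq d-e$.

Let $Y$ be the image of $X$ under projection from $y$, let $\eta$ be the degree
of this projection, and let $\Gamma=Y\cap V(x_1,\dots,x_n)$. The argument for
(\ref{hz}), with the form $x_0^t$ now included in $U_t$ when $t<\eta$, gives
$$h_Z(t)\geq\sum_{0\leq j\leq\min\{t,\eta-1\}}h_\Gamma(t-j).$$
We use this only to see that $y$ can be excluded in the required degree, and
for that a direct construction is shorter. If $d\geq 2e-1$, then
$P\geq d-e-1\geq e-2$, so $P+d-e+1\geq d-1$. If $d\leq2e-2$, we still have
$P+d-e+1\geq d-e+1$. In either case it is enough to find a form of degree at
most $d-e+1$ in $I$ which does not vanish at $y$.

The cone over $X$ with vertex $y$ is not contained in $X$. We argue by
induction on $e$ for arbitrary varieties, the case $e=1$ being clear. Let
$w\in X$ be a general point, and project from $w$. The image $X'$ has
dimension $n$ and codimension $e-1$. If the image of $y$ is not in $X'$, we
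apply the induction to $X'$, whose degree is at most $d-1$. Otherwise the line
$\overline{wy}$ is a secant or tangent line of $X$ for general $w$, so
$\eta\geq2$. In that case take a general linear form $x_0$, and take
$x_1,\dots,x_{n+1}$ general among the forms vanishing at $y$. We return to the
determinantal construction, which we now describe for this case.

Let $A=K[x_1,\dots,x_{n+1}]$, and let $\pi:X\to\PP^n$ be the corresponding
finite flat map. Its centre contains $y$, and $Z$ is one of its fibres. The
function field of $X$ is generated over that of $Y$ by $z=x_0/x_{n+1}$, so the
characteristic polynomial of $x_0$ over $A$ is a form of degree $d$ in $I$ which
is monic in $x_0$. It does not vanish at $y$. Finally
$d=\eta\deg Y\geq2e$, so $P\geq d-e-1\geq e-1$ and $d\leq P+d-e+1$.

To complete the induction we record what it proves: every point outside a
nondegenerate variety of degree $d$ and codimension $e$ is excluded by a form
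in its ideal of degree at most $\max\{d-e+1,\,2(d-e)\}$. This bound does not
increase under the projection from $w$, and in the case $\eta\geq2$ we have
$d\leq2(d-e)$. Since $P\geq d-e-1$, it is at most $P+d-e+1$. This proves the
theorem.

\section{Examples and open problems}

We now show that the order $d^2/e$ in (3.1) and (3.2) is attained. All our
examples are families of cones over finite sets. The first lemma says that such
a family is Cohen-Macaulay as soon as the Hilbert function of the finite set
does not jump.

Let $S$ be a smooth projective variety of dimension $\nu\geq1$, and let $L$ and
$M$ be very ample line bundles on $S$. Let $W$ be the space of linear forms on
a projective space $\PP(W)$, with hyperplane bundle $H$. We write $\pi$ for all
projections to $S$. Let $\Gamma\subseteq S\times\PP(W)$ be a smooth irreducible
subvariety, finite and surjective over $S$, and assume:
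\begin{itemize}
\item[$(*)$] the fibres $\Gamma_u$, $u\in S$, span $\PP(W)$ and all have the
same Hilbert function.
\end{itemize}
Let ${\cal R}_j$ be the image and ${\cal I}_j$ the kernel of
$\Sym^jW\otimes\cO_S\to\pi_*(H^j|_\Gamma)$. For an integer $r\geq1$ put
$${\cal E}=L^{\oplus r}\oplus(W\otimes M),\qquad
{\cal A}=\Sym(L^{\oplus r})\otimes\bigoplus_{j\geq0}({\cal R}_j\otimes M^j).$$
Then ${\cal A}$ is a graded quotient of $\Sym{\cal E}$. Since ${\cal E}$ is a
sum of very ample line bundles, we obtain closed embeddings
$$X={\bf Proj}_S\,{\cal A}\subseteq\PP({\cal E})\subseteq\PP(H^0({\cal E})).$$

\head{Lemma 4.1.} {\em
The scheme $X$ is a nondegenerate locally Cohen-Macaulay variety of dimension
$n=\nu+r$. It is smooth outside the $(n-1)$-dimensional subvariety
$\PP(L^{\oplus r})$. Its degree is the top self-intersection number of
$\cO(1)$ on $\PP_\Gamma(\pi^*L^{\oplus r}\oplus(H\otimes\pi^*M))$.}

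\head{Proof.}
The map $\Gamma\to S$ is flat. By $(*)$, the map of vector bundles defining
${\cal R}_j$ has constant rank. So ${\cal R}_j$ is locally free, and the fibre
of $\bigoplus{\cal R}_j$ at $u$ is the homogeneous coordinate ring of
$\Gamma_u$. This ring is Cohen-Macaulay of dimension one. The fibre of
${\cal A}$ is a polynomial ring in $r$ variables over it. Hence $X\to S$ is
flat with Cohen-Macaulay fibres of dimension $r$, and $X$ is Cohen-Macaulay.

The scheme $X$ is integral, because $\bigoplus{\cal R}_j$ is contained in the
sheaf of domains $\bigoplus\pi_*(H^j|_\Gamma)$. It is nondegenerate, because
${\cal A}_1={\cal E}$. Finally ${\bf Proj}_S\bigoplus{\cal R}_j=\Gamma$. So the
natural map from the projective bundle over $\Gamma$ to $X$ is an isomorphism
over the complement of $\PP(L^{\oplus r})$. This gives the remaining assertions.

\head{Example 4.2.}
Take a general pencil of plane cubics. Its general member is smooth. All its
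members are integral, since the other cubics form a set of codimension two.
Blowing up the nine base points gives an elliptic surface
${\cal C}\subseteq\PP^1\times\PP^2$ over $S=\PP^1$. Let $E_1,\dots,E_9$ be the
exceptional curves, and let $B=3H-\sum E_i=-K_{\cal C}$ be the class of a fibre.

For an integer $\lambda\geq0$ put
$$\Phi=H-E_1+2\lambda(E_2-E_3)+2\lambda^2B .$$
We claim that $|\Phi|$ has no base points. Translations of the generic fibre
extend to automorphisms of ${\cal C}$. The class $H-E_1$ has degree two on the
fibres. So translation by a suitable multiple of $E_2-E_3$ carries it to a
class which agrees with $\Phi$ on the generic fibre. As all fibres are
integral, the two classes differ by a multiple of $B$. Both have square zero
and fibre degree two, so they are equal. Since $|H-E_1|$ has no base points,
the claim follows.

Let $s$ and $b$ be positive integers with $s\equiv1\pmod3$. The class
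$s\Phi+H+bB$ is very ample. Let $\Gamma$ be a smooth irreducible curve in it,
and put $k=(2s+4)/3\geq2$. From $\Phi^2=0$, $\Phi\cdot B=2$ and
$\Phi\cdot H=1+6\lambda^2$ we get
$$\mu:=\Gamma\cdot B=2s+3=3k-1,\qquad
\delta:=\Gamma\cdot H=s(1+6\lambda^2)+1+3b,$$
$$\Gamma^2=2\delta+4sb-1 .$$
On each fibre, $jH-\Gamma$ has degree $3(j-k)+1$. This degree is never zero, so
on an integral cubic it determines the number of sections. Hence $(*)$ holds.

Let ${\cal K}_j=\pi_*\cO_{\cal C}(jH-\Gamma)$. It is the image of ${\cal I}_j$
under the surjection $\Sym^jW\otimes\cO_S\to\pi_*\cO_{\cal C}(jH)$. It vanishes
for $j<k$. For $j=k$ the higher direct image vanishes, and ${\cal K}_k$ is a
line bundle, say $\cO_{\PP^1}(-\theta)$. Riemann-Roch on ${\cal C}$ gives
$1-\theta=1+\frac12((kH-\Gamma)^2+1)$, that is,
$$\theta=(k-1)\delta-\frac{k^2}{2}-2sb .$$

Now let $n\geq2$ and $m\geq1$. We apply (4.1) with $L=\cO(1)$, $M=\cO(m)$ and
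$r=n-1$. We obtain a locally Cohen-Macaulay $n$-fold $X\subseteq\PP^{2n+3m}$ of
degree
$$d=\mu\sigma+\delta,\qquad\mbox{where }\sigma=n-1+m .$$
Its singular locus has dimension at most $n-1$, and its tangent spaces have
dimension at most $\dim\PP({\cal E})=n+2$. So the union of all secant lines and
all tangent spaces has dimension at most $2n+1$. For every $e$ with
$n+1\leq e\leq n+3m$, a general linear projection therefore maps $X$
isomorphically onto a variety $X'\subseteq\PP^{n+e}$.

\head{Claim.} {\em $\eq(X')\geq\theta-k(m-1)$.}

\vspace{5mm}

We may assume that the right side is at least $2$. The quotient
${\cal E}\to L$ onto the first summand defines a line $\Lambda\subseteq X$. The
graded ideal of $X$ in $\Sym{\cal E}$ is
$\Sym(L^{\oplus r})\otimes\bigoplus({\cal I}_j\otimes M^j)$. The surjection
${\cal I}_k\to{\cal K}_k$ kills $W{\cal I}_{k-1}$, because ${\cal K}_{k-1}=0$.
So this ideal maps onto the graded module
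$\bigoplus_{t\geq k}L^{t-k}\otimes{\cal K}_k\otimes M^k$, on which
$\Sym{\cal E}$ acts through $\Sym L$. Hence the conormal sheaf ${\cal N}$ of
$X$ in $\PP^{2n+3m}$ maps onto
$${\cal Q}=\cO_\Lambda(k(m-1)-\theta).$$
Let ${\cal N}'$ be the conormal sheaf of $X'$. The cokernel of
${\cal N}'\to{\cal N}$ is the relative cotangent bundle of the linear
projection, restricted to $X$. It is a sum of copies of $\cO_X(-1)$, so it has
no nonzero map to ${\cal Q}$. Thus ${\cal N}'\to{\cal Q}$ is nonzero. If
${\cal I}_{X'}(t)$ is globally generated, then ${\cal Q}(t)$ has a nonzero
section. This proves the claim.

\head{Remark.}
Take $n=2$, $s=4$ and $m=\lambda=b=1$. Then $\mu=11$, $\delta=32$, $k=4$ and
$\theta=80$. We get a Cohen-Macaulay surface of degree $54$ in $\PP^5$ which
cannot be defined by equations of degree less than $80$.

\vspace{5mm}

In (4.2) the degree is a sum of terms in $\mu$ and $\delta$, while $\theta$ is
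essentially $\mu\delta/3$. Balancing the two terms gives the lower bound stated
in the introduction.

\head{Theorem 4.3.} {\em
For every $\varepsilon>0$ there is a constant $C$ with the following property.
For all integers $n\geq2$, $e\geq n+1$ and $d\geq Ce$, there is a nondegenerate
locally Cohen-Macaulay variety $X$ of dimension $n$, codimension $e$ and degree
$d$ such that
$$\reg(X)\geq\eq(X)\geq(1-\varepsilon)\,\frac{d^2}{4(e+2n+C)} .$$}

\head{Proof.}
Let $C_0$ be a large integer, and put
$m_0=\max\{C_0,\lceil(e-n)/3\rceil\}$. Choose $m\in\{m_0,m_0+1,m_0+2\}$ such
that $\sigma=n-1+m$ satisfies $d\equiv2\sigma+2\pmod3$. Then
$$e\leq n+3m,\qquad\sigma\geq C_0,\qquad3\sigma\leq e+2n+3C_0+5 .$$
We take $C\geq3C_0+5$ so large that $d\geq Ce$ implies $d\geq C_0\sigma$. All
implied constants below are absolute.

Choose $s\equiv1\pmod3$ with $s=d/(4\sigma)+O(1)$, and put
$\delta=d-(2s+3)\sigma$. Then $\delta=d/2+O(\sigma)$ and
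$\delta\equiv2\pmod3$. Let $\lambda\geq0$ be the largest integer with
$s(1+6\lambda^2)+4\leq\delta$, and put
$$b=\frac{\delta-1-s(1+6\lambda^2)}{3}.$$
This is a positive integer. We have $\lambda=O(\sqrt\sigma)$, and the
maximality of $\lambda$ gives $b\leq2s(2\lambda+1)$.

With these parameters, (4.2) yields a variety of dimension $n$, codimension $e$
and degree exactly $d$. Here $k=d/(6\sigma)+O(1)$ and $m\leq\sigma$, so
$$\theta-k(m-1)=\frac{d^2}{12\sigma}+O(d)+O\!\left(\frac{d^2}{\sigma^{3/2}}\right)
=\frac{d^2}{12\sigma}\left(1+O(C_0^{-1/2})\right).$$
For $C_0$ large in terms of $\varepsilon$, the theorem follows from the claim
in (4.2).

\vspace{5mm}

We turn to the individual modules $H^i_\m(R)$. The top two always end in a
degree linear in $d$. Indeed, $a_{n+1}(R)\leq\rho-n-1$ by (2.1), and
$a_n(R)\leq d-e-n$ by \cite{GLP} applied to a general curve section. For each
of the others, the quadratic upper bound of (2.6) has the correct order in $d$.

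\head{Theorem 4.4.} {\em
Let $1\leq i\leq n-1$. There are an integer $N$, a constant $c>0$, and
nondegenerate locally Cohen-Macaulay $n$-folds in $\PP^N$ of arbitrarily large
degree $d$, such that $a_i(R)\geq c\,d^2$.}

\head{Proof.}
Let $S$ be an abelian variety of dimension $i$, and let $\Theta$ be a symmetric
very ample line bundle on $S$. Let $D\subseteq S$ be a smooth curve cut out by
$i-1$ general members of $|\Theta^2|$. The inverse of an ample bundle on $S$
has cohomology only in degree $i$. So the Koszul complex of $D$ shows that
\begin{equation}\label{res}
H^0(S,\Theta')\cong H^0(D,\Theta'|_D)
\quad\mbox{for every $\Theta'$ numerically equivalent to $\Theta$.}
\end{equation}
Put $h=2i$ and $H=\Theta^h|_D$. Since $\omega_D=\Theta^{h-2}|_D$, the bundle
$H$ has degree at least $2g(D)+1$. It therefore embeds $D$ as a projectively
normal curve in $\PP(W)$, where $W=H^0(D,H)$.

We write points of $S\times D$ as $(u,y)$, and we write $\Theta_u$, $\Theta_y$,
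$\Theta_{y+au}$ for the pullbacks of $\Theta$ under the indicated maps to $S$.
Let $k$ be large and put $s=(k-1)h-1$. The bundle
$$\Theta_{y-u}^{\,s}\otimes\Theta_y^{\,h}\otimes\Theta_u$$
is very ample. Let $\Gamma$ be the zero scheme of a general section. It is
smooth and irreducible. Vanishing on a fibre $\{u\}\times D$ imposes at least
$\dim W>i$ conditions on a section, so $\Gamma$ is finite over $S$.

On each fibre, $H^j(-\Gamma)$ is the restriction of a bundle numerically
equivalent to $\Theta^{(j-k)h+1}$. For $j<k$ it has negative degree, and for
$j>k$ it is nonspecial. For $j=k$ it has exactly $h^0(\Theta)$ independent
sections, by (\ref{res}). Hence $(*)$ holds.

The theorem of the cube gives
$\Theta_{y+su}\otimes\Theta_{y-u}^{\,s}\cong
\Theta_y^{\,s+1}\otimes\Theta_u^{\,s^2+s}$. With $t=s^2+s+1$ we get
$$H^k(-\Gamma)\cong\Theta_{y+su}\otimes\Theta_u^{-t}.$$
By (\ref{res}), pulling back sections gives an isomorphism
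$H^0(\Theta)\otimes\cO_S\cong\pi_*\Theta_{y+su}$. So there is an exact sequence
\begin{equation}\label{seq}
0\to H^0(\Theta)\otimes\cO_S\to H^0(D,H^k)\otimes\Theta^t\to
{\cal R}_k\otimes\Theta^t\to0 .
\end{equation}

Apply (4.1) with $L=M=\Theta$ and $r=n-i$. The ambient space of $X$ does not
depend on $k$. Both $d=\deg X$ and the length of $\Gamma_u$ are linear in the
class of $\Gamma$, so they are $O(s)$. For large $k$ the integer $t$ therefore
exceeds the regularity of the fibres of $X\to S$. It follows that
$H^q(X,\cO_X(t))=H^q(S,{\cal A}_t)$ for all $q$. The bundle
${\cal R}_k\otimes\Theta^t$ is a direct summand of ${\cal A}_t$.

If $i\geq2$, then $H^i_\m(R)_t=H^{i-1}(X,\cO_X(t))$. By (\ref{seq}) this
contains
$$H^{i-1}({\cal R}_k\otimes\Theta^t)\cong H^0(\Theta)\otimes H^i(\cO_S)\neq0 .$$
If $i=1$, then $H^1_\m(R)_t$ is the cokernel of $T_t\to H^0({\cal A}_t)$. The
component of this map in $H^0({\cal R}_k\otimes\Theta^t)$ factors through the
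sections of the middle term of (\ref{seq}). So the cokernel maps onto
$H^0(\Theta)\otimes H^1(\cO_S)\neq0$.

In both cases $a_i(R)\geq s^2+s+1$, while $d=O(s)$. By (3.1), $d$ tends to
infinity with $s$. This proves the theorem.

\head{Remark.}
For $n\geq3$ we may take $i=2$. So even the regularity of $\cO_X$ has no bound
linear in $d$ on the class of locally Cohen-Macaulay varieties.

\vspace{5mm}

Our results leave three gaps. First, the upper and lower bounds for $\reg(X)$
differ by a factor of order $n$, and (4.3) does not cover codimension
$e\leq n$.

\head{Problem 1.}
Is there an absolute constant $C$ such that $\reg(X)\leq Cd^2/e$ for all
locally Cohen-Macaulay varieties?

\vspace{5mm}

Second, let $e/n$ and $d/e$ tend to infinity. By (3.2) and (4.3), the largest
value of $e\cdot\eq(X)/d^2$ then lies asymptotically between $1/4$ and $1/2$.

\head{Problem 2.}
Does this value converge, and is the limit $1/4$?

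\vspace{5mm}

Third, our examples are singular in codimension one. In particular they do not
bear on the Eisenbud-Goto conjecture for smooth varieties.

\head{Problem 3.}
Find the order of growth of the regularity of normal locally Cohen-Macaulay
varieties.

\begin{thebibliography}{99}

\bibitem{Ba} E. Ballico, On singular curves in the case of positive
characteristic, Math. Nachr. 141 (1989), 267--273.

\bibitem{CCMPV} G. Caviglia, M. Chardin, J. McCullough, I. Peeva and
M. Varbaro, Regularity of prime ideals, Math. Z. 291 (2019), 421--435.

\bibitem{CLM} G. Caviglia, Y. Liang and C. Meng, Explicit Stillman bounds for
all degrees, arXiv:2507.19617.

\bibitem{Ch} J. Choe, Castelnuovo-Mumford regularity of unprojections and the
Eisenbud-Goto regularity conjecture, arXiv:2206.06151.

\bibitem{EG} D. Eisenbud and S. Goto, Linear free resolutions and minimal
multiplicity, J. Algebra 88 (1984), 89--133.

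\bibitem{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, On a theorem of
Castelnuovo, and the equations defining space curves, Invent. Math. 72 (1983),
491--506.

\bibitem{HT} T. H. H\`a and T. N. Trung, The regularity function of symbolic
powers of homogeneous ideals, arXiv:2612.09107.

\bibitem{Han} J. I. Han, Surface counterexamples to the Eisenbud-Goto
conjecture, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{HMV} L. T. Hoa, R. M. Mir\'o-Roig and W. Vogel, On numerical
invariants of locally Cohen-Macaulay schemes in $\PP^n$, Hiroshima Math. J. 24
(1994), 299--316.

\bibitem{HM} L. T. Hoa and C. Miyazaki, Bounds on Castelnuovo-Mumford
regularity for generalized Cohen-Macaulay graded rings, Math. Ann. 301 (1995),
587--598.

\bibitem{HV} L. T. Hoa and W. Vogel, Castelnuovo-Mumford regularity and
hyperplane sections, J. Algebra 163 (1994), 348--365.

\bibitem{Jo} J.-P. Jouanolou, Th\'eor\`emes de Bertini et applications,
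Progress in Mathematics 42, Birkh\"auser, 1983.

\bibitem{Kw} S. Kwak, Generic projection methods and Castelnuovo regularity of
projective varieties, arXiv:math/9804114.

\bibitem{MP} J. McCullough and I. Peeva, Counterexamples to the Eisenbud-Goto
regularity conjecture, J. Amer. Math. Soc. 31 (2018), 473--496.

\bibitem{MV} C. Miyazaki and W. Vogel, Bounds on cohomology and
Castelnuovo-Mumford regularity, J. Algebra 185 (1996), 626--642;
arXiv:alg-geom/9602021.

\bibitem{NS} U. Nagel and P. Schenzel, Degree bounds for generators of
cohomology modules and Castelnuovo-Mumford regularity, Nagoya Math. J. 152
(1998), 153--174.

\bibitem{SV} J. St\"uckrad and W. Vogel, Castelnuovo bounds for locally
Cohen-Macaulay schemes, Math. Nachr. 136 (1988), 307--320.

\end{thebibliography}

\appendix
\section*{Correction to the proof of (3.2)}

The treatment of points outside $X$ in the proof of (3.2) contains unnecessary
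steps, and it aims at degree $d-e+1$ where only $2(d-e)$ is proved and needed.
The following argument replaces everything after the first paragraph of that
proof.

\head{Claim.} {\em Let $X$ be a nondegenerate variety of degree $d$ and
codimension $e\geq1$, and let $y\notin X$. Then some form in $I$ of degree at
most $2(d-e)$ does not vanish at $y$.}

\vspace{5mm}

A general $(e-1)$-plane through $y$ misses $X$. The cone over $X$ whose vertex
is a hyperplane of this plane not containing $y$ is a hypersurface of degree at
most $d$, and it misses $y$. This proves the claim when $d\geq2e$, and in
particular when $e=1$.

Now let $d<2e$, so that $e\geq2$, and use induction on $e$. The projection from
$y$ is finite on $X$. Its image is nondegenerate of codimension $e-1$, so it
has degree at least $e$. Since $d<2e$, the projection is birational. Hence, for
a general point $w\in X$, the line $\overline{wy}$ meets $X$ only at $w$ and is
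not tangent there. The projection $X'$ of $X$ from $w$ therefore does not
contain the image of $y$. The variety $X'$ has dimension $n$, codimension $e-1$
and degree at most $d-1$. Pulling back the form given by induction proves the
claim.

Since $P\geq d-e-1$, we have $2(d-e)\leq P+d-e+1$. Together with the first
paragraph of its proof, this gives (3.2).

\end{document}
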